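# Minimum Fill-In in Linear Time on Bounded Treewidth, and a Polylogarithmic Approximation for Chordal Completion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Minimum Fill-In is fixed-parameter tractable by treewidth, in linear time. The same holds for the operation count of sparse Cholesky factorization and for every strictly increasing convex elimination cost. The proof has a parallel in Gima's optimality predicates: optimal solutions can decompose finitely along separators even when arbitrary solutions do not. An exchange lemma from the proof also gives an $O(\log^2 n)$-approximation for the number of edges of a smallest chordal supergraph. The previous ratio was polynomial in $n$. On planar and minor-free graphs our ratio is constant.

## 1. Introduction

To *eliminate* a vertex of a graph $G=(V,E)$, make its neighborhood a clique and delete it. For an ordering $\pi$ of $V$, let $d_\pi(v)$ be the degree of $v$ when it is eliminated. A *cost function* is a strictly increasing convex function $g:\mathbb N\to\mathbb Z$. An ordering is *$g$-optimal* if it minimizes $\sum_v g(d_\pi(v))$.

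For $g(j)=j$, the optimum is the least number of edges in a chordal supergraph of $G$. This is Minimum Fill-In, one of Garey and Johnson's twelve open problems, proved NP-hard by Yannakakis [Y]. For $g(j)=(j+1)^2$, it is the least operation count of a sparse Cholesky factorization, which is also NP-hard to compute [LN]. Write $n=|V|$.

### Previous results

**Exact algorithms.** Minimum Fill-In is polynomial on graphs with polynomially many minimal separators [BT]. It can also be solved in time $2^{O(\sqrt\phi\log\phi)}+n^{O(1)}$, where $\phi$ is the number of added edges [FV]. Neither result gives polynomial time on bounded treewidth. Graphs of treewidth two can already have exponentially many minimal separators and $\phi=\Omega(n)$.

Bodlaender and Fomin [BF] handle a related sum-of-bags objective for treewidth two. The algorithms of [BK, BP] work for every fixed treewidth, but they minimize the largest clique, an objective that conflicts with fill-in [LN, DS]. I know of no earlier algorithm for Minimum Fill-In that is polynomial for every fixed treewidth.

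**Approximation.** For the total number of edges of the chordal supergraph, Agrawal, Klein and Ravi [AKR] obtained the ratios $O(|E|^{1/4}\log^{3.5}n)$ and $O(\sqrt\Delta\log^4n)$, where $\Delta$ is the maximum degree. To my knowledge these remain the best; see the account in [CS]. On planar graphs, nested dissection gives ratio $O(\log n)$ [LRT]. A constant ratio on all graphs would refute the Small Set Expansion conjecture [WAPL].

### New results

Throughout, $f$ denotes a computable function, and arithmetic on costs takes unit time.

**Theorem 1.** Let $G$ have treewidth at most $k$, let $g$ be a cost function, and put $K=5k+4$.

1. Every $g$-optimal ordering has all elimination degrees at most $K$.
2. A $g$-optimal ordering can be found in time $f(k)\,n$.
3. Let $\mathrm{Opt}_g(X_0,\dots,X_K)$ mean that some $g$-optimal ordering $\pi$ has $X_j=\{v:d_\pi(v)=j\}$ for all $j$. Let $\psi$ be a $\mathsf{CMSO}_2$ formula that may use these predicates for several cost functions. In time $f(k,|\psi|)\,n^2$ one can find an assignment satisfying $\psi$ or report that none exists.

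Part 3 decides, for example, whether every minimum-fill ordering also minimizes the operation count. It also computes the smallest clique number of a minimum triangulation, a parameter studied in [GC].

**Theorem 2.** There is a randomized algorithm with expected polynomial running time whose output ordering $\pi$ always satisfies
$$\sum_v d_\pi(v)^p\le (c\log n)^{p+1}\min_{\pi^*}\sum_v d_{\pi^*}(v)^p\qquad\text{for all }p\ge1,$$
where $c$ is an absolute constant. The same ordering approximates the number of edges of a smallest chordal supergraph within $O(\log^2n)$, and the operation count within $O(\log^3n)$. On $K_h$-minor-free graphs, $\log n$ can be replaced by a constant depending only on $h$.

Theorem 2 concerns the objective of [AKR]. It gives no ratio for the number of added edges alone, for which see [NSS].

### Method and credit

Gima [G] observed that an objective value can split across a separator in unboundedly many ways, yet only boundedly many combinations matter for optimal solutions. The surviving combinations are selected by numerical comparisons on the given instance.

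An analogous unbounded object here is the way two elimination processes interleave across a separator. Optimality first bounds the degrees (Section 4). Comparing degree increments then leaves only boundedly many alternations (Section 5). As a result, the optimal degree vectors are exactly one of Gima's $\mathrm{Argmin}$ families on an auxiliary graph. Part 3 of Theorem 1 uses his theorem, while the classical optimization theorem suffices for the last step of part 2.

Lemma 3 is related to the exchange arguments of Thomas [T] and Korhonen [Ko]. Lemma 5 is a version of the dealternation of [BK, BP] that controls every individual degree. Section 7 uses spreading constraints [ENRS] and repeatedly shrinks a deletion set, as in [GLLMW].

## 2. Preliminaries

For $X\subseteq V$, let $N(X)$ be the set of vertices outside $X$ with a neighbor in $X$, and let $N[X]=X\cup N(X)$. Write $a^+=\max(a,0)$.

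We also use orderings $\pi$ of a subset $U\subseteq V$. For $v\in U$, let $C_\pi(v)$ be the component of $v$ in $G[\{u\in U:u\le_\pi v\}]$. When $v$ is eliminated, its neighborhood is $N(C_\pi(v))$ [RTL]. Thus
$$d_\pi(v)=|N(C_\pi(v))|.$$
From now on, "degree" means elimination degree. We use four standard facts; see [R, RTL, L, RS].

**(F1)** For an ordering $\pi$ of $V$, join each $v$ to $N(C_\pi(v))$. The resulting graph $G_\pi$ is a chordal supergraph of $G$ with perfect elimination ordering $\pi$. If $\pi$ is a perfect elimination ordering of a chordal graph $H\supseteq G$, then $G_\pi\subseteq H$.

**(F2)** In a chordal graph, all perfect elimination orderings have the same multiset of numbers of later neighbors. Any clique can be placed last in such an ordering.

**(F3)** An *elimination forest* is a rooted forest $F$ on $V$ with two properties. Every edge of $G$ joins an ancestor to a descendant, and every descendant set $D(v)$, which includes $v$, is connected in $G$. Put $d_F(v)=|N(D(v))|$. For every ordering $\pi$ of $V$, the sets $C_\pi(v)$ are the descendant sets of an elimination forest. Conversely, if $\pi$ lists children before parents, then $C_\pi(v)=D(v)$.

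**(F4)** If $G$ has treewidth at most $k$ and $R\subseteq V$, there is a set $Y$ of at most $k+1$ vertices such that each component of $G-Y$ contains at most $|R|/2$ vertices of $R$.

We also use three algorithmic results. In the first two, the input is a graph with $N$ vertices and treewidth $w$, possibly with vertex and edge labels.

**(T1)** [ALS, CM] Given an $\mathsf{MSO}_2$ formula $\varphi$, one can find in time $f(w,|\varphi|)N$ a satisfying assignment that minimizes a given linear function of the sizes of the free set variables.

**(T2)** [G] Extend $\mathsf{CMSO}_2$ by atoms $\vec X\in\mathrm{Argmin}_c(\varphi)$, where $c$ is additive and $\varphi$ has no free variables besides $\vec X$. Such an atom says that $\vec X$ minimizes $c$ among the tuples satisfying $\varphi$. For a formula $\psi$ of this logic, one can find a satisfying assignment, or report that none exists, in time $f(w,|\psi|)N^2$.

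**(T3)** Given nonnegative edge lengths on $G$, one can sample in polynomial time a partition of $V$ into clusters of diameter at most $1/4$ in the shortest-path metric of $G$. Each ball of radius $\delta$ meets several clusters with probability at most $\beta\delta$. Here $\beta=O(\log n)$ in general [Ba], and $\beta$ depends only on $h$ for $K_h$-minor-free graphs [KPR, AGGNT].

## 3. An exchange lemma

A *split* $(Y;A_1,\dots,A_q)$ is a partition of $V$, with empty parts allowed, that has no edge between distinct classes $A_i$. The next lemma adjusts a split so that the separator $Y$ can be postponed without increasing the degrees of the other eliminated vertices.

**Lemma 3.** Let $R\subseteq V$, let $\pi$ order $V\setminus R$, and let $(Y;A_1,\dots,A_q)$ be a split with weights $0\le w_i\le\sigma$. In polynomial time one can find a split $(Y';A'_1,\dots,A'_q)$ with the following properties.

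- **(a)** $|Y'|\le|Y|$, and $A'_i\cap R\subseteq A_i\cap R$ for all $i$.
- **(b)** $\sum_i w_i|N(A_i')|\le\sum_iw_i|N(A_i)|+2\sigma|Y|$.
- **(c)** The restriction $\pi'$ of $\pi$ to $V\setminus(R\cup Y')$ satisfies $d_{\pi'}(v)\le d_\pi(v)$ on its domain.
- **(d)** Extend $\pi'$ by the vertices of some of the sets $A'_i\cap R$, in any order. Then the $j$-th last vertex of such a set has degree at most $|N(A'_i)|+j-1$.

*Proof.* Suppose some $C=C_\pi(v)$ and some current class $A$ satisfy
$$|N(C\cap A)|>|N(C)|.\tag{1}$$
Move all of $C$ into $A$, and move $N(C)\setminus A$ into $Y$. The result is again a split. In terms of the split before the move, define
$$Q=Y\cap C,\qquad P=N(C)\setminus(A\cup Y),\qquad Z=(N(C)\cap Y)\setminus N(A).$$
The move removes $Q$ from $Y$ and adds $P$.

A vertex of $N(C\cap A)$ that lies in $C$ belongs to $Q$. One that lies outside $C$ belongs both to $N(C)$ and to $N[A]$, so it is in neither $P$ nor $Z$. Hence
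$$|N(C\cap A)|\le|Q|+|N(C)|-|P|-|Z|,$$
and (1) gives
$$|Q|>|P|+|Z|.\tag{2}$$
Each move therefore shrinks $Y$. Repeat until (1) never holds, which takes at most $n$ moves. Since $C\cap R=\emptyset$, no class ever gains a vertex of $R$. This proves (a).

For $y\in Y$, let $W(y)$ be the total weight of the classes adjacent to $y$, and put $\Phi=\sum_{y\in Y}\max(2\sigma,W(y))$. Then
$$\sum_iw_i|N(A_i)|\le\Phi\le\sum_iw_i|N(A_i)|+2\sigma|Y|.$$
After a move, a vertex of $P$ is adjacent to at most two classes, namely its former class and the enlarged $A$. It therefore contributes $2\sigma$. A vertex that stays in $Y$ can become newly adjacent only to the enlarged $A$, and only if it lies in $Z$. So $\Phi$ changes by at most $2\sigma(|P|-|Q|)+\sigma|Z|$, which is nonpositive by (2). This proves (b).

For (c), let $v\in A_i'\setminus R$. The set $C_{\pi'}(v)$ is a component of $G[C_\pi(v)\cap A'_i]$. Since (1) fails for the final split,
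$$d_{\pi'}(v)\le|N(C_\pi(v)\cap A'_i)|\le d_\pi(v).$$

In (d), no vertex of $Y'$ is eliminated, so the component of the given vertex lies in $A_i'$. Its neighbors lie in $N(A'_i)$ or among the $j-1$ vertices of $A_i'$ that are not yet eliminated. ∎

## 4. Optimal orderings have small degrees

**Lemma 4.** If $G$ has treewidth at most $k$, then every $g$-optimal ordering has all degrees at most $5k+4$.

*Proof.* Subtract a constant so that $g(0)=0$. The increments $\gamma_j=g(j)-g(j-1)$ are positive and nondecreasing. Put $y=k+1$, and suppose that an optimal ordering has a vertex of degree $m-1\ge5y$.

Its chordal supergraph contains a clique $R$ of size $m$. By (F1) and (F2), there is an ordering $\pi$ of $V\setminus R$ such that
$$\mathrm{OPT}\ge\sum_{v\notin R}g(d_\pi(v))+\sum_{j=0}^{m-1}g(j)=\sum_{v\notin R}g(d_\pi(v))+\sum_{j\ge1}\gamma_j(m-j)^+.\tag{3}$$

Take $Y$ from (F4), let the classes be the components of $G-Y$, and apply Lemma 3 with zero weights. The numbers $r_i=|A_i'\cap R|$ are each at most $m/2$ and sum to at most $m$.

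Order $V$ by taking $\pi'$, then $R\setminus Y'$, then $Y'$. By (c), the first block costs at most $\sum_{v\notin R}g(d_\pi(v))$. Let $\nu_j$ count the vertices of $R\cup Y'$ whose new degree is at least $j$. These vertices cost $\sum_{j\ge1}\gamma_j\nu_j$ in total. We claim that
$$\nu_j\le(m+2y-2j)^+.$$

If $j\le y$, the last $j$ vertices have degree below $j$, so $\nu_j\le m+y-j\le m+2y-2j$.

If $j>y$, no vertex of $Y'$ is counted, and (d) gives $\nu_j\le\sum_i(r_i-(j-y))^+$. When at least two terms are positive, this sum is at most $m-2(j-y)$. When exactly one is positive, it is at most $m/2-(j-y)\le m-2(j-y)$. The claim follows.

Put $\delta_j=(m-j)^+-(m+2y-2j)^+$. This is nonpositive for $j\le2y$ and nonnegative for $j\ge2y$. By (3), the new ordering is cheaper than OPT by at least
$$\sum_{j\ge1}\gamma_j\delta_j\ \ge\ \gamma_{2y}\sum_{j\ge1}\delta_j\ \ge\ \gamma_{2y}\left(\frac{m(m-1)}2-\frac{(m-1+2y)^2}4\right).$$
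Since $2y\le0.4(m-1)$, the subtracted term is at most $0.49(m-1)^2$. The saving is positive, a contradiction. ∎

## 5. Few alternations suffice

Fix a tree decomposition of $G$ of width at most $k$, with tree $T$. For an edge $e$ of $T$, let $S_e$ be the intersection of the bags at its ends. The other vertices form two *sides* $A_e$ and $B_e$, according to the component of $T-e$ in which they appear. No edge of $G$ joins the two sides.

These separations are nested. For any edges $e,e'$ of $T$, the sides can be named so that
$$A_{e'}\subseteq A_e\quad\text{and}\quad B_e\subseteq B_{e'}.\tag{4}$$
An edge of an elimination forest *crosses* $e$ if it joins $A_e$ to $B_e$.

**Lemma 5.** Let $F_0$ be an elimination forest with all degrees at most $K$. There is an elimination forest $F$ such that $d_F(v)\le d_{F_0}(v)$ for every $v$, and every edge of $T$ is crossed at most $L=2(k+1)^2(2K+4)$ times.

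*Proof.* Among the elimination forests with $d_F\le d_{F_0}$ pointwise, choose $F$ to minimize the number of crossings, summed over all edges of $T$. Fix $e$, and write $S,A,B$ for $S_e,A_e,B_e$.

If $u$ is a child of $v$, then $v$ has a neighbor in $D(u)$. Indeed, $D(v)$ is connected, and $N(D(u))$ consists of proper ancestors of $u$.

**Grouping.** Call $u$ *active* if $D(u)$ meets $S$. If $u$ is inactive, the connected set $D(u)$ lies on one side. The parent of $u$ is adjacent to $D(u)$, so it is not on the opposite side. Thus every edge crossing $e$ joins an active vertex to its parent.

Group the active vertices by the pair
$$\big(D(v)\cap S,\ N(D(v))\cap S\big).$$
The first coordinates form a laminar family of at most $2|S|$ nonempty sets. The vertices sharing a first coordinate form a vertical path. Going up this path, the second coordinate only grows, so it takes at most $|S|$ values. Hence there are at most $2(k+1)^2$ groups, and each is a vertical path.

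Consider a group $v_0,\dots,v_r$, listed upward. For $i\ge1$, the set $P_i=D(v_i)\setminus D(v_{i-1})$ consists of $v_i$ and the subtrees of its other children. It is connected and avoids $S$, so it lies on one side.

Divide $v_1,\dots,v_r$ into maximal *runs* of consecutive vertices on the same side. A run is *inner* if it is neither first nor last. For a run $I$, let $P_I=\bigcup_{v_i\in I}P_i$. Let $\mathrm{inc}(I)$ be the degree of the top vertex of $I$ minus the degree of the path vertex just below $I$.

**Claim.** There are no inner runs $I,J$, with $J$ directly above $I$, such that $\mathrm{inc}(I)\ge0\ge\mathrm{inc}(J)$.

Suppose there are, say with $I\subseteq A$ and $J\subseteq B$. Swap the two runs on the path, letting each vertex keep its children off the path. Each $v\in J$ loses $P_I$ from its descendant set, and each $v\in I$ gains $P_J$. All other descendant sets are unchanged.

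*The result is an elimination forest.* Comparability changes only between $P_I$ and $P_J$, and no edge of $G$ joins these sets. For connectivity, let $D$ be the descendant set of the path vertex just below $I$. Each $v_i\in J$ has a neighbor in $D(v_{i-1})$, and this neighbor is not in $P_I$. By induction along $J$, each set $D(v_i)\setminus P_I$ is connected. In particular $D\cup P_J$ is connected, and hence so is $D(v)\cup P_J$ for each $v\in I$.

*No degree increases.* Consider sets $X$ with $D(v_0)\subseteq X\subseteq D(v_r)$. They all have the same $X\cap S$ and the same $N(X)\cap S$. Moreover, $N(X)\cap A$ depends only on $X\cap A$, and $N(X)\cap B$ depends only on $X\cap B$. So the swap changes each degree in $J$ by $-\mathrm{inc}(I)\le0$, and each degree in $I$ by $\mathrm{inc}(J)\le0$.

*The number of crossings drops.* The swap replaces three forest edges by three others with the same multiset of endpoints. Since both runs are inner, all three old edges cross $e$, while only one new edge does.

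Now take any other edge $e'$ of $T$, and name the sides as in (4). An old edge with an end in $A_{e'}$ has its other end in $B_e\subseteq B_{e'}$. So the number of old edges crossing $e'$ equals the number of their endpoints in $A_{e'}$, counted with multiplicity. Each new edge crossing $e'$ uses one of these endpoints. Thus the number of crossings of $e'$ does not increase.

This contradicts the choice of $F$ and proves the claim.

**Counting.** By the claim, the increments of the inner runs, read upward, consist of negative terms, then at most one zero, then positive terms. Degrees are integers in $[0,K]$, so there are at most $2K+1$ inner runs and at most $2K+3$ runs in total. The edge from a vertex of the group to its parent can cross $e$ only if that vertex is $v_0$ or the top of a run. Each group therefore contributes at most $2K+4$ crossings. ∎

## 6. Proof of Theorem 1

Part 1 is Lemma 4. Put $K=5k+4$ and take $L$ from Lemma 5.

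**The auxiliary graph.** In time $f(k)n$, compute a tree decomposition of width at most $k$ whose tree $T$ has $O(n)$ nodes and maximum degree three [Bo]. For each edge of $T$, create $L$ new vertices, called its *ports*, and add them to the bags at both ends. Make every enlarged bag a clique, and mark the original sets $V$ and $E$ by labels. The resulting graph $G^+$ has $O(Ln)$ vertices and treewidth at most $k+3L$.

Every forest $F$ given by Lemma 5 has a subdivision in $G^+$ whose subdividing vertices are ports. To see this, let $uv$ be an edge of $F$. If $u$ and $v$ share a bag, then $uv$ is an edge of $G^+$. Otherwise, take the shortest path in $T$ from a bag containing $u$ to a bag containing $v$. The edge $uv$ crosses every edge of this path, and we route it through one unused port of each. Lemma 5 guarantees that there are enough ports.

**The formula.** Let $\theta(M,Z,X_0,\dots,X_K)$ state the following on $G^+$.

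- The edge set $M$ forms a forest on $V(G^+)$, with exactly one vertex of $Z$ in each component. For $v\in V$, write $D(v)$ for the set of $u\in V$ whose $M$-path to $Z$ contains $v$.
- Every edge $uv\in E$ has $u\in D(v)$ or $v\in D(u)$, and every $G[D(v)]$ is connected.
- The sets $X_0,\dots,X_K$ partition $V$, and $|N_G(D(v))|=j$ whenever $v\in X_j$.

This is an $\mathsf{MSO}_2$ formula that depends only on $K$. Put $\varphi(\vec X)=\exists M\,\exists Z\,\theta$ and $c_g(\vec X)=\sum_jg(j)|X_j|$. We claim that
$$G\models\mathrm{Opt}_g(\vec X)\iff G^+\models\vec X\in\mathrm{Argmin}_{c_g}(\varphi).\tag{5}$$

If $\theta$ holds, the ancestor order restricted to $V$ defines an elimination forest with descendant sets $D(v)$. By (F3), every tuple satisfying $\varphi$ is therefore the degree partition of an ordering of cost $c_g(\vec X)$.

Conversely, take any $g$-optimal ordering. By Lemma 4, its forest $F_0$ has degrees at most $K$. Lemma 5 gives a forest $F$ with $d_F\le d_{F_0}$. Since $g$ is strictly increasing, optimality forces $d_F=d_{F_0}$. The subdivision of $F$, with the unused ports as isolated roots, shows that this degree partition satisfies $\varphi$. Together, these two observations prove (5).

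For part 2, apply (T1) to $\theta$ and $c_g$, and list $V$ in a postorder of the resulting forest. For part 3, relativize all variables and incidences of $\psi$ to the marked copy of $G$, substitute (5) for each optimality predicate, and apply (T2). ∎

**Remark.** Lemma 4 alone gives an explicit $n^{5k+O(1)}$ algorithm. There are $O(n^{K+1})$ connected sets $C$ with $|N(C)|\le K$, because each is a component of $G-N(C)$. For these sets compute
$$\mathrm{opt}(C)=g(|N(C)|)+\min_{v\in C}\ \sum_{C'\text{ component of }G[C]-v}\mathrm{opt}(C'),$$
giving all other sets the value $\infty$. Then sum over the components of $G$. On planar graphs this takes time $2^{O(\sqrt n\log n)}$.

## 7. Proof of Theorem 2

The algorithm maintains a *core* $R$ of uneliminated vertices and an ordering of $V\setminus R$. Each round halves the core. A round may return eliminated vertices to the core, and Lemma 3 ensures that this does not increase the degrees of the others.

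Let $\beta$ be as in (T3), and put $\rho=\lceil2\beta+8\rceil$ and $\lambda=32\rho$.

**Lemma 6.** Given vertex weights $x_u\ge0$, one can find in expected polynomial time a set $Y$ with $|Y|\le\rho\sum_ux_u$ and the following property. Any two vertices in the same component of $G-Y$ are joined by a path of $G$ of total vertex weight at most $1/2$.

*Proof.* Give each edge $uv$ the length $\max(x_u,x_v)$, and sample a partition by (T3). Put $u$ in $Y$ if $x_u>1/4$, or if the ball of radius $x_u$ around $u$ meets several clusters. Then $\mathbb E|Y|\le(\beta+4)\sum_ux_u$. By Markov's inequality, resampling achieves the size bound in at most two trials on average.

For an edge $uv$ of $G-Y$ with $x_u\ge x_v$, the vertex $v$ lies in the ball around $u$. So each component of $G-Y$ lies in one cluster. Finally, a path of length at most $1/4$ that ends outside $Y$ has vertex weight at most $1/4+1/4$. ∎

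### The linear program

Let $r=|R|\ge1$, let $t\ge1$ be an integer, and put $s=\lambda t$. The program $\mathrm{LP}(R,t)$ has nonnegative variables $x_u$, $z_u$ and $p_{vu}$ for $u\in V$ and $v\in R$. Its constraints are
$$p_{vv}\ge1,\qquad p_{vu'}\ge p_{vu}-x_u\quad\text{for every ordered pair of adjacent }u,u',$$
$$\sum_{v\in R}p_{vu}\le s+z_u\quad\text{for every }u,\qquad\sum_uz_u\le2tr,\qquad\sum_ux_u\le\frac{4r}\lambda.$$

**Lemma 7.** If some ordering $\pi^*$ of $V$ has at most $r/\lambda$ vertices of degree at least $t$, then $\mathrm{LP}(R,t)$ is feasible.

*Proof.* Call those vertices *high* and the others *low*. Let $F$ be the forest of $\pi^*$, and put $Q(v)=\{v\}\cup N(D(v))$, which is a clique of $G_{\pi^*}$. Let $X$ be the union of the sets $Q(v)$ of size greater than $2t$.

We first show that $|X|\le2r/\lambda$. In any clique of $G_{\pi^*}$, only the last $t$ vertices can be low. So each low vertex of $X$ has at least $t+1$ earlier high neighbors in $G_{\pi^*}$. For the same reason, each high vertex has at most $t$ later low neighbors. By double counting, $X$ contains at most $r/\lambda$ low vertices, which gives the bound.

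Process $F$ from the leaves upward. Mark a vertex $a$ if at least $s$ vertices of $R\cap D(a)$ lie outside all previously marked subtrees. At most $r/s$ vertices are marked. Define the *regions* to be the marked singletons and the components of $F$ minus the marked vertices. Each region contains at most $s$ vertices of $R$. Put
$$Y^*=X\cup\bigcup_{a\text{ marked}}Q(a).$$
Each $Q(a)$ either lies in $X$ or has size at most $2t$. Hence $|Y^*|\le2r/\lambda+2tr/s=4r/\lambda$.

Let $U$ be a component of $G-Y^*$, and let $c$ be its last vertex in $\pi^*$. Then $U\subseteq D(c)$. Since $c\notin X$, we have $|N(D(c))|<2t$.

We claim that every $u\in N[U]\cap D(c)$ lies in the region of $c$. Otherwise there is a marked vertex $a$ with $u\in D(a)$ and $c\notin D(a)$. Take a path in $G$ from $u$ to $c$ whose vertices after $u$ all lie in $U$. When it first leaves $D(a)$, it enters $N(D(a))\subseteq Y^*$, a contradiction.

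Now let $x$ be the indicator of $Y^*$. For $v\in R\cap Y^*$, let $p_{v\cdot}$ be the indicator of $\{v\}$. For $v\in R\setminus Y^*$, with component $U_v$ and last vertex $c_v$, let $p_{v\cdot}$ be the indicator of $N[U_v]$. These choices satisfy the first line of constraints.

Let $z_u$ count the vertices $v\in R\setminus Y^*$ with $u\in N(D(c_v))$. Then $\sum_uz_u\le2tr$. By the claim, every other $v$ with $p_{vu}=1$ lies in the region of $u$. There are at most $s$ such vertices, so all constraints hold. ∎

### Halving the core

**Lemma 8.** Suppose we are given an ordering $\pi$ of $V\setminus R$ and a solution of $\mathrm{LP}(R,t)$. In expected polynomial time one can find a set $R'$ with $|R'|\le r/2$ and an ordering of $V\setminus R'$ in which

- each $v\notin R\cup R'$ has degree at most $d_\pi(v)$, and
- each $v\in R\setminus R'$ has degree at most $96\lambda t$.

*Proof.* Lemma 6 gives a set $Y$ with $|Y|\le4\rho r/\lambda=r/8$. Let $A_1,\dots,A_q$ be the components of $G-Y$, and put $r_i=|A_i\cap R|$.

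If $v\in A_i\cap R$ and $u\in N[A_i]$, then $p_{vu}\ge1/2$. Indeed, $u$ is equal or adjacent to some $w\in A_i$. Sum the edge constraints along the path from $v$ to $w$ given by Lemma 6, followed by the edge $wu$ if $u\ne w$. Counting these pairs with $u\in R\cup Y$ gives
$$\sum_ir_i\big(r_i+|N(A_i)|\big)\le2\sum_{u\in R\cup Y}(s+z_u)\le\tfrac94rs+4tr\le3rs.\tag{6}$$

Call $i$ *large* if $r_i>24s$. By (6), the large indices have $\sum r_i\le r/8$. Apply Lemma 3 with $\sigma=24s$, taking $w_i=0$ for large $i$ and $w_i=r_i$ otherwise. Property (b) and (6) give
$$\sum_iw_i|N(A_i')|\le3rs+48s\cdot r/8=9rs.$$

Call $i$ *bad* if it is large or if $|N(A'_i)|>72s$. The bad indices have $\sum r_i\le r/8+r/8$. Put
$$R'=Y'\cup\bigcup_{i\text{ bad}}(A'_i\cap R).$$
By (a), $|R'|\le3r/8$.

Order $V\setminus R'$ by taking $\pi'$ and then the sets $A_i'\cap R$ for the indices that are not bad. The first degree bound is (c). The second follows from (d), since $72s+24s=96\lambda t$. ∎

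### The algorithm

Components can be treated separately, so assume that $G$ is connected and $n\ge2$. Start with $R=V$. While $R\ne\emptyset$, find the least integer $t\ge1$ for which $\mathrm{LP}(R,t)$ is feasible, and apply Lemma 8. By Lemma 7, $t\le n$. There are $O(\log n)$ rounds, each taking expected polynomial time.

Let $d_1\ge\dots\ge d_n$ be the degrees of the output. Let $d_1^*\ge\dots\ge d^*_n$ be those of any other ordering. Since $G$ is connected, $d^*_{n-1}\ge1$.

Consider a round with core size $r$, and put $j=\lfloor r/\lambda\rfloor+1\le n-1$. At most $j-1\le r/\lambda$ of the starred degrees exceed $d_j^*$. By Lemma 7, the round uses $t\le d_j^*+1\le2d_j^*$.

Assign each vertex to the last round in which it leaves the core. Its degree never increases afterwards. So a round with core size $r$ is assigned at most $r$ vertices, each of final degree at most $192\lambda\,d^*_{\lfloor r/\lambda\rfloor+1}$.

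Fix $i$. Core sizes at least halve, so the rounds with $r<i/2$ are assigned fewer than $i$ vertices in total. Among the $i$ vertices of largest degree, one is therefore assigned to a round with $r\ge i/2$. Hence
$$d_i\le192\lambda\;d^*_{\lceil i/(2\lambda)\rceil}\qquad\text{for all }i.\tag{7}$$

Each index on the right occurs for at most $2\lambda$ values of $i$, so
$$\sum_id_i^{\,p}\le2\lambda\,(192\lambda)^p\sum_j(d_j^*)^p.$$
Inequality (7) remains true when every degree is increased by one, which covers the operation count $\sum_i(d_i+1)^2$. By (T3), $\lambda=O(\log n)$ in general, and $\lambda$ depends only on $h$ for $K_h$-minor-free graphs. ∎
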